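\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}
\newcommand{\hA}{\widehat A}
\newcommand{\bj}{\mathbf j}
\newcommand{\der}{\mathrm{der}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Nm}{\mathrm{Nm}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\let\eps=\epsilon
\let\Ga=\Gamma
\let\ga=\gamma

\newtheorem{thm}{Theorem}[section]
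\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exmp}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Character values and cusp forms]{Character values and the number of
cusp forms over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a split, almost simple, simply connected group, $X$ a curve over
$\FF_q$ and $S$ a non-empty finite set of places of $X$. We count the cuspidal
automorphic representations of $G$ that are Steinberg at the places in~$S$.
Firstly, we prove an unconditional formula for their number, at arbitrary level
and in every characteristic.

Secondly, we read the terms of this formula as character values of finite
reductive groups. For unramified or tame conditions outside $S$, we deduce that
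the number varies with the field of constants as in a Lefschetz fixed point
formula. In the unramified case, and in characteristic prime to the order of
the Weyl group, the resulting Euler characteristic is that of a character
variety of the dual group. This proves, for all types, automorphic analogues of
conjectures of Deligne on counting local systems.
\end{abstract}

\maketitle

\section{Introduction}
Drinfeld \cite{Dr81} counted the irreducible $\ell$-adic local systems of rank
two on a curve over a finite field which are fixed by the $m$th power of
Frobenius. As a function of $m$, his answer has the shape of a Lefschetz fixed
point formula. Deligne \cite{De15} conjectured that this persists in higher
rank and with prescribed ramification. Here we treat the automorphic form of
this problem for groups of arbitrary type.

Let $k=\FF_q$ have characteristic $p$ and put $k_m=\FF_{q^m}$. Let $X$ be a
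smooth, projective, geometrically connected curve of genus $g$ over $k$, with
function field $K$ and ad\`eles $\bA$. Let $S\ne\emptyset$ be a finite set of
places, of total degree $\kappa$. Write $U=X\setminus S=\operatorname{Spec}A$,
$\hA=\prod_{v\notin S}\cO_v$ and $K_S=\prod_{v\in S}K_v$. Let $G$ be a split,
almost simple, simply connected $k$-group of rank $r$, with split maximal torus
$T$, Weyl group $W$ and simple roots $\Pi$. For a finite-dimensional smooth
complex representation $\rho$ of $G(\hA)$ set
$$\cN(\rho):=\dim\Hom_{G(K_S)\times G(\hA)}
  \big(\St_S\boxtimes\rho,\ \mathcal A_0\big),$$
where $\St_S$ is the Steinberg representation of $G(K_S)$ and $\mathcal A_0$ is
the space of cusp forms on $G(K)\backslash G(\bA)$. Thus $\cN(1)$ counts, with
multiplicities, the cuspidal representations that are Steinberg in $S$ and
unramified elsewhere. They are expected to correspond to irreducible local
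systems for the dual group $G^*$ with regular unipotent monodromy in $S$. Let
$\cN_m$ be the same number for $X_m:=X\otimes k_m$ and the preimage $S_m$
of~$S$. Deligne's conjectures suggest three properties:
\begin{itemize}
\item[(1)] there are finitely many $n_i\in\ZZ$ and $\beta_i\in\CC^\times$ with
 $\cN_m=\sum_i n_i\beta_i^m$ for all $m\ge1$;
\item[(2)] each $\beta_i$ can be taken to be a root of unity times a monomial
 in $q$ and the eigenvalues of Frobenius on $H^1(X_{\bar k})$;
\item[(3)] $\sum_i n_i$ is the Euler characteristic of the corresponding space
 of complex local systems.
\end{itemize}

\begin{conj}\label{c:main}
 Properties {\rm(1)} and {\rm(2)} hold for all $G$, $X$ and $S$ as above.
\end{conj}

For $\mathrm{GL}_n$ the corresponding statement is due to Deligne and Flicker
\cite{DF13} when $|S|\ge2$, to Flicker \cite{Fl15} when $n=2$ and $|S|=1$, and
to Yu \cite{Yu23} in the everywhere unramified case. For general groups, Yu
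\cite{Yu21} related multiplicities of generic cuspidal types of depth zero to
Hitchin moduli spaces. In the Steinberg case, Gross \cite{Gr11} and Fukayama
\cite{Fu} expressed multiplicities through $L$-values, assuming a trace formula
in positive characteristic. Fukayama conjectured property~(1) for the resulting
sum and verified it for $\mathrm{SL}_n$ with $n$ prime, $\mathrm{Sp}_4$ and
$\mathrm{Sp}_6$. To our knowledge the general case has remained open.

We also allow tame ramification. Let $S'$ be a finite set of closed points
of~$U$. For $v\in S'$ choose a maximal torus $T_v$ of $G$ over the residue
field $k_v$ and a character $\theta_v$ of $T_v(k_v)$. To a place $v'$ of $X_m$
above $v$ attach the Deligne--Lusztig character $R_{T_v}^G(\theta_v\circ\Nm)$
of $G(k_{v'})$, where $\Nm$ is the norm. Let $\rho_m$ be the external product
of these virtual characters, and extend $\cN$ linearly.

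\begin{thm}\label{t:lefschetz}
 Conjecture~\ref{c:main} is true. More generally, {\rm(1)} and {\rm(2)} hold
 for the numbers $\cN(\rho_m)$ attached to $(X_m,S_m)$.
\end{thm}

Consider homomorphisms from the fundamental group of a surface of genus $g$
with $\kappa$ punctures to $G^*(\CC)$ which send the loops around the punctures
to regular unipotent elements. Let $\cM$ be the variety of conjugacy classes of
those whose image lies in no proper parabolic subgroup.

\begin{thm}\label{t:euler}
 Suppose that $2g-2+\kappa>0$ and $p\nmid|W|$. If $\cN_m=\sum_i n_i\beta_i^m$,
 then $\sum_i n_i=\chi(\cM)$.
\end{thm}

Both results rest on an explicit formula. Write the zeta function of $U$ as
$$Z_U(x)=\frac{\prod_{l=1}^n(1-\alpha_lx)}{1-qx},\qquad n=2g-1+\kappa.$$
The $\alpha_l$ are the eigenvalues of Frobenius on $H^1(X_{\bar k})$ together
with $\kappa-1$ roots of unity. For a connected reductive $k$-group $H$ with
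generalised degrees $(d_i,\eps_i)$ (see \S\ref{s:values}) put
$$L_U(H):=\prod_i Z_U(\eps_iq^{d_i-1}).$$
This is the partial $L$-value of the motive of $H$ in the sense of \cite{Gr97}.
For $I\subseteq\Pi$ let $P_I=M_IN_I$ be the standard parabolic subgroup. Let
$\rho_I$ be the representation of $M_I(\hA)$ on the $N_I(\hA)$-invariants
of~$\rho$. Set
$$\Lambda_I(\rho):=\sum_{[t]}\tr\rho_I(t)\,L_U\big(C_{M_I}(t)\big),$$
where the sum runs over the semisimple conjugacy classes of $M_I(k)$.

\begin{thm}\label{t:formula}
 For every $\rho$ we have
 $$\dim\rho^{G(\hA)}+(-1)^{r|S|}\cN(\rho)
   =\sum_{I\subseteq\Pi}(-1)^{r-|I|}\Lambda_I(\rho).$$
\end{thm}

If $|S|\ge2$ then $Z_U(1)=0$, so only $I=\Pi$ contributes, and we obtain the
formula predicted by Gross's method.

The difficulty in passing from Theorem~\ref{t:formula} to
Theorem~\ref{t:lefschetz} is that the terms $L_U(H)$ have denominators. We
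remove them with the idea underlying the partial character tables of Kessar,
Malle and Semeraro \cite{KMS}. There, the value of an almost character at $t$
is a fake degree for the reflection coset of the centraliser of $t$, and sums
of such fake degrees are expected to obey the divisibility laws of character
theory. We use their formula from right to left: the numerator of $L_U(C(t))$
is a value of a product of almost characters. Moreover, fake degrees are traces
on coinvariant algebras, and these algebras are the fibres of a single vector
bundle on the quotient of a torus by $W$. This allows us to treat all $m$ at
once by Dwork's trace formula \cite{Dw60}.

For Theorem~\ref{t:formula} we avoid the trace formula. We use Brown's formula
for Euler characteristics \cite{Br82} and the unstable region of the building
introduced by Serre \cite[II.2.9]{Se80} and Quillen \cite{Gr82}. The semisimple
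terms are then summed as over number fields in \cite{Ko88,GP05}.
Theorem~\ref{t:euler} uses the point counting method of \cite{HRV08}; see
\cite{KNP} for regular monodromy. All our counts are of automorphic forms, and
we prove no bijection with $\ell$-adic local systems. We do not treat
$S=\emptyset$, nor groups that are not simply connected.

In \S\ref{sec:back} we collect facts on character values and Euler
characteristics. In \S\ref{sec:base} we study scalar products with the
Steinberg character under base change. Theorem~\ref{t:formula} is proved in
\S\ref{sec:formula}, and Theorems~\ref{t:lefschetz} and~\ref{t:euler} in
\S\ref{sec:proofs}, which ends with explicit results for $\mathrm{SL}_2$
and~$G_2$.

\section{Background}\label{sec:back}

\subsection{Character values at semisimple elements}\label{s:values}
Let $H$ be a connected reductive $k$-group. Frobenius determines a coset
$W_H\phi$ of its Weyl group, acting on the complexified cocharacter lattice
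$V$. The \emph{generalised degrees} $(d_i,\eps_i)$ are the degrees and
$\phi$-eigenvalues of a system of basic invariants of $W_H$. As the coset is
rational, this multiset is stable under $\eps_i\mapsto\eps_i^{-1}$. Put
$$D_H:=\prod_i(1-\eps_iq^{d_i})=(-1)^{\rk_kH}|H(k)|_{p'}.$$
Let $a(H)$ be the multiplicity of $(1,1)$, that is, the dimension of the
maximal split central torus. The theorems of Molien and Solomon \cite{So63}
give
\begin{equation}\label{e:solomon}
 \frac1{|W_H|}\sum_{u\in W_H\phi}\frac{\det(1-yu)}{\det(1-xu)}
 =\prod_i\frac{1-y\eps_ix^{d_i-1}}{1-\eps_ix^{d_i}}.
\end{equation}

Let $M=M_I$. Its derived group is simply connected, so the centralisers
$C(t):=C_M(t)$ of semisimple elements are connected. For a maximal $k$-torus
$T'$ of $M$ and semisimple $t\in M(k)$ we have, by \cite[Prop.~7.5.3]{Ca85},
\begin{equation}\label{e:DL}
 R_{T'}^M(\theta)(t)=\sum_{t'\in T'(k),\ t'\sim t}
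  \theta(t')\,\frac{D_{C(t')}}{D_{T'}}.
\end{equation}
If $T'$ has type $u$ then $D_{T'}=\det(1-qu)$, and the quotient in \eqref{e:DL}
is the trace of $qu$ on the coinvariant algebra of $W_{C(t')}$. The Steinberg
character $\St$ of $M(k)$ vanishes off the semisimple elements, and its values
\cite[Thm~6.5.9]{Ca85} give
\begin{equation}\label{e:St}
 \langle f,\St\rangle_{M(k)}=(-1)^r\sum_{[t]}\frac{f(t)}{D_{C(t)}}
\end{equation}
for any class function $f$.

For $0\le j\le r$ let
$R_j:=|W_M|^{-1}\sum_{w\in W_M}\tr(w,\wedge^jV)R_{T_w}^M(1)$ be the almost
character belonging to $\wedge^jV$. For $\bj\in\{0,\dots,r\}^n$ write
$R_\bj=\prod_lR_{j_l}$, $\alpha^\bj=\prod_l\alpha_l^{j_l}$ and
$|\bj|=\sum_l j_l$.

\begin{lem}\label{l:almost}
 Let $t\in M(k)$ be semisimple and $(d_i,\eps_i)$ the generalised degrees of
 $C(t)$. Then $\sum_j(-y)^jR_j(t)=\prod_i(1-y\eps_iq^{d_i-1})$. Consequently
 $$\Lambda_I(\rho)=(-1)^r\sum_\bj(-1)^{|\bj|}\alpha^\bj\,
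   \langle\rho_IR_\bj,\St\rangle_{M(k)}.$$
\end{lem}

\begin{proof}
By \cite[Lemma~5.6]{KMS}, which for $M$ follows from \eqref{e:DL}, $R_j(t)$ is
the fake degree of $\wedge^jV$ for the coset of $C(t)$. This is the average of
$\tr(u,\wedge^jV)D_{C(t)}/\det(1-qu)$ over that coset. Now \eqref{e:solomon}
gives the first claim. It shows that
$L_U(C(t))=D_{C(t)}^{-1}\prod_l\sum_j(-\alpha_l)^jR_j(t)$, and we conclude
by~\eqref{e:St}.
\end{proof}

\subsection{$L^2$-Euler characteristics}\label{s:L2}
Let $Z$ be a group with von Neumann algebra $\mathcal L$. For a bounded complex
$C$ of $\CC Z$-modules let $b_j(C)$ be the von Neumann dimension of
$\operatorname{Tor}_j^{\CC Z}(\mathcal L,C)$. Put $\chi_Z(C)=\sum_j(-1)^jb_j(C)$
when $\sum_jb_j(C)<\infty$, and $\chi^{(2)}(Z)=\chi_Z(\CC)$. We use the
following facts from \cite[Chaps~6 and~7]{Lu02}.
\begin{itemize}
\item[(E1)] $\chi_Z$ is invariant under quasi-isomorphisms and additive in
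 exact sequences. The $b_j$ are additive for arbitrary direct sums.
\item[(E2)] $b_j(\CC[Z/D])$ is the $j$th $L^2$-Betti number of $D$. In
 particular $\chi_Z(\CC[Z/D])=1/|D|$ if $D$ is finite.
\item[(E3)] (Cheeger--Gromov) All $L^2$-Betti numbers of a group with an
 infinite amenable normal subgroup vanish.
\end{itemize}
Suppose that $Z$ acts on a finite-dimensional contractible complex, that the
cell stabilisers $Z_\sigma$ are finite and fix their cells pointwise, and that
the sum of $1/|Z_\sigma|$ over the orbits converges. It follows that
$\chi^{(2)}(Z)=\sum_\sigma(-1)^{\dim\sigma}/|Z_\sigma|$.

\section{Scalar products under base change}\label{sec:base}
In this section $M=M_I$ is fixed. Choose an embedding
$\bar k^\times\hookrightarrow\CC^\times$. Let $\cT$ be the complex torus with
the same character lattice $X^*$ as $T$, and $\pi\colon\cT\to\cQ:=\cT/W_M$ the
quotient map. By Steinberg's theorem the stabiliser $W_t\le W_M$ of $t\in\cT$ is
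a reflection group. Exponential coordinates identify $\pi$ near $t$ with
$V\to V/W_t$. Hence $\cQ$ is smooth and $\pi$ is finite and flat.

Let $\psi$ denote the map $t\mapsto t^q$ on $\cT$ and the induced map on $\cQ$.
The semisimple classes of $M(k_m)$ correspond bijectively to the fixed points
$z=\pi(t)$ of $\psi^m$ on $\cQ$. The coset of the centraliser is
$\{w\in W_M\mid w\psi^m(t)=t\}$. For $w$ in this coset, $w\psi^m$ is the linear
map $q^mw$ in exponential coordinates at $t$.

\subsection{Trace families}

\begin{defn}
 A \emph{$\psi^d$-bundle} is a finitely generated projective $\CC[\cQ]$-module
 $\cE$ with an additive map $\Phi\colon\cE\to\cE$ such that
 $\Phi(he)=(h\circ\psi^d)\Phi(e)$ for $h\in\CC[\cQ]$ and $e\in\cE$. It induces
 linear maps of fibres $\cE_{\psi^dz}\to\cE_z$. A sequence $(f_m)_{m\ge1}$ of
 class functions on the groups $M(k_m)$ is a \emph{trace family} if there is a
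 $\psi$-bundle with $f_m(z)=\tr(\Phi^m,\cE_z)$ for all $m$ and all semisimple
 classes $z$ of $M(k_m)$.
\end{defn}

Taking tensor products shows that a product of trace families is a trace
family. Let $\rho_{m,I}$ be obtained from the virtual character $\rho_m$ of the
introduction by Harish-Chandra restriction to $M$ at each place. We regard it as
a class function on $M(k_m)$.

\begin{prop}\label{p:families}
 The almost characters $R_j$ of the groups $M(k_m)$ form a trace family, and so
 do the $\rho_{m,I}$.
\end{prop}

\begin{proof}
The cotangent space of $\cQ$ at a fixed point $z=\pi(t)$ of $\psi^m$ is the
space of indecomposable invariants of $W_t$. So $\psi^m$ has the eigenvalues
$\eps_iq^{md_i}$ on it, where the $(d_i,\eps_i)$ belong to the centraliser over
$k_m$. By Lemma~\ref{l:almost}, the module of $j$-forms on $\cQ$ with
$\Phi=q^{-j}\psi^*$ realises $R_j$.

For the second claim we may assume $S'=\{v\}$. Identify $k_v$ with $k_d$, and
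let $T_v$ have type $w\in W$. With $\Psi=w\psi^d$ we have
$T_v(k_{de})=\cT^{\Psi^e}$, and $\Nm(t)=t\,\Psi(t)\cdots\Psi^{e-1}(t)$. Choose
$\lambda\in X^*$ which restricts to $\theta_v$ on $\cT^\Psi$. Consider the
finite flat map
$$\mathcal Z:=(W_M\backslash W)\times\cT\longrightarrow\cQ,\qquad
  (W_Mx,t)\mapsto\pi(xt).$$
The endomorphism $\widetilde\Psi(W_Mx,t)=(W_Mxw^{-1},\Psi t)$ of $\mathcal Z$
lies over $\psi^d$. So $\cE=\CC[\mathcal Z]$ with
$\Phi(h)=\lambda\cdot(h\circ\widetilde\Psi)$ is a $\psi^d$-bundle.

Let $z$ be fixed by $\psi^{de}$. The fibre $\cE_z$ is a product of local rings,
and only those at fixed points of $\widetilde\Psi^e$ contribute to the trace of
$\Phi^e$. Such a point $(W_Mx,t)$ satisfies $u:=xw^ex^{-1}\in W_M$ and
$t\in\cT^{\Psi^e}$. Its local ring is the coinvariant algebra of $W_{xt}$. On
the associated graded algebra, $\Phi^e$ is $\theta_v(\Nm\,t)$ times the map
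induced by $q^{de}u$. By \eqref{e:DL}, the sum of these traces over $t$ is the
value at $z$ of $R_{T_u}^M({}^x(\theta_v\circ\Nm))$. Now sum over the cosets
$W_Mx$ fixed by $w^e$. The Mackey formula for a torus and a Levi subgroup
\cite[Chap.~9]{DM20} gives
$$\tr(\Phi^e,\cE_z)={}^*\!R^G_MR^G_{T_v}(\theta_v\circ\Nm)(z),$$
where the groups are taken over $k_{de}$.

Finally let $\cE'=\bigotimes_{j=0}^{d-1}(\psi^j)^*\cE$. It is a $\psi$-bundle
via the maps
$$\cE'_{\psi z}\to\cE'_z,\qquad e_1\otimes\dots\otimes e_d\mapsto
  \Phi(e_d)\otimes e_1\otimes\dots\otimes e_{d-1}.$$
Put $c=\gcd(d,m)$. At a fixed point $z$ of $\psi^m$, the $m$th iterate permutes
the tensor factors in $c$ cycles, and its trace is
$\prod_{j=0}^{c-1}\tr(\Phi^{m/c},\cE_{\psi^jz})$. The places above $v$ are the
factors of $k_d\otimes k_m\cong k_{dm/c}^{\,c}$, where
$a\otimes b\mapsto(ab^{q^j})_j$. Hence this product is $\rho_{m,I}(z)$.
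\end{proof}

\subsection{The trace formula}
The next statement is an equivariant form of Dwork's trace formula. In view of
\eqref{e:St} it is also a Woods Hole fixed point formula for $\psi$ on $\cQ$.

\begin{prop}\label{p:dwork}
 If $(f_m)$ is a trace family, then there is an endomorphism $\Theta$ of a
 finite-dimensional complex vector space such that
 $\langle f_m,\St\rangle_{M(k_m)}=\tr\Theta^m$ for all $m\ge1$.
\end{prop}

\begin{proof}
We have $(-1)^r\det(1-q^mw)=\det(w)\,|\cT^{w\psi^m}|$. So \eqref{e:St} and
\eqref{e:solomon} with $y=0$ give
\begin{equation}\label{e:average}
 \langle f_m,\St\rangle=\frac1{|W_M|}\sum_{w\in W_M}
  \frac{\det w}{|\cT^{w\psi^m}|}\sum_{t\in\cT^{w\psi^m}}f_m(t).
\end{equation}
After adding a complement on which $\Phi=0$, we may assume that $\cE$ is free.
Then $\Phi$ is given by a matrix $B$ over $\CC[X^*]^{W_M}$, and
$f_m(t)=\tr B_m(t)$ with $B_m=B\,(B\circ\psi)\cdots(B\circ\psi^{m-1})$.

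Let $\delta$ be the linear operator on $\CC[X^*]$ sending $e^\lambda$ to
$e^{\lambda/q}$ if $\lambda\in qX^*$, and to $0$ otherwise. On row vectors over
$\CC[X^*]$ define $\Theta(h)=\delta(hB)$. Then $\Theta$ commutes with $W_M$, and
$\Theta^m(h)=\delta^m(hB_m)$. Choose a $W_M$-invariant norm on
$X^*\otimes\RR$ and a constant $c$ such that all exponents occurring in $B$ have
norm at most $(q-1)c$. The finite-dimensional space $E$ of row vectors whose
exponents have norm at most $c$ is stable under $\Theta$ and $W_M$.

The trace of $w\Theta^m$ on $E$ is the sum, over $\|\lambda\|\le c$, of the
coefficients of $e^{q^mw^{-1}\lambda-\lambda}$ in $\tr B_m$. All exponents in
$B_m$ have norm at most $(q^m-1)c$, so we may as well sum over all
$\lambda\in X^*$. The characters $e^{q^mw^{-1}\lambda-\lambda}$ are exactly
those trivial on $\cT^{w\psi^m}$. Thus $\tr(w\Theta^m,E)$ is the average of
$f_m$ over $\cT^{w\psi^m}$. By \eqref{e:average}, the restriction of $\Theta$ to
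the $\det$-isotypic part of $E$ is as required.
\end{proof}

\begin{prop}\label{p:eigen}
 Let $f_m=\rho_{m,I}R_\bj$, and let $\Theta$ be as in
 Proposition~\ref{p:dwork}.
 \begin{enumerate}
 \item[\rm(a)] Every non-zero eigenvalue of $\Theta$ is a root of unity times a
  non-negative integral power of $q$.
 \item[\rm(b)] There is a polynomial in $\ZZ[x]$ whose value at any prime power
  $q\equiv1\pmod{|W|}$ is $\langle R_\bj,\St\rangle_{M(\FF_q)}$.
 \end{enumerate}
\end{prop}

\begin{proof}
We first show that $\tr\Theta^m$ is a rational function of $q^m$ when $m$ runs
over the multiples of some $m_0$. For $W'\le W_M$ let $D=\cT^{W'}$. The group
$D/D^\circ$ is killed by $|W|$, because the norm map of $W'$ sends $\cT$ into
$D^\circ$. If $w$ normalises $W'$, then
$$|D^{w\psi^m}|=|(D/D^\circ)^{w\psi^m}|\cdot|(D^\circ)^{w\psi^m}|.$$
The second factor is a polynomial in $q^m$. The first depends only on $q^m$
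modulo $|W|$, so it is constant for sufficiently divisible $m$.

Suppose $S'=\emptyset$. In \eqref{e:average}, $f_m(t)$ is then a polynomial in
$q^m$ depending only on $w$ and the $w$-stable subgroup $W_t$. M\"obius
inversion over the $w$-stable subgroups reduces the claim to the numbers
$|D^{w\psi^m}|$. This argument also shows that $\langle R_\bj,\St\rangle$ is
given by a single rational function for all prime powers $q\equiv1\pmod{|W|}$.

Suppose $S'\ne\emptyset$. Replacing $q$ by a power, we may assume that all
$v\in S'$ have degree one and all $T_v$ are split. By \eqref{e:DL} and the
Mackey formula, $f_m$ vanishes on the semisimple classes not meeting
$\cT^{\psi^m}$. On $\cT^{\psi^m}$ it is a polynomial in $q^m$ depending only on
$W_t$, times a sum of characters $\theta\circ\Nm$, with the characters $\theta$
of $\cT^\psi$ independent of $m$. By \eqref{e:St} and M\"obius inversion, it
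remains to consider the sum of $\theta\circ\Nm$ over $D^{\psi^m}$. Write $D$ as
the product of $D^\circ$ and a finite group. For sufficiently divisible $m$ we
see that $\Nm(D^{\psi^m})=(D^\circ)^\psi$. So the sum is either always $0$ or
always $|D^{\psi^m}|$, and the claim follows.

Let $b\in\CC[\CC^\times]$ be the formal sum of the non-zero eigenvalues of
$\Theta^{m_0}$, and let $x=[q^{m_0}]$. By the claim and the linear independence
of the functions $m\mapsto\beta^m$, there is a non-zero polynomial $h$ with
$h(x)b\in\CC[x^{\pm1}]$. Since $\CC[\CC^\times]$ is free over the domain
$\CC[x^{\pm1}]$, with a basis of coset representatives, we get
$b\in\CC[x^{\pm1}]$. So $b$ is a sum of powers of $x$. No negative power occurs,
because $|W|^n\tr\Theta^m$ is a scalar product of virtual characters and hence
an integer. This proves~(a). It also shows that the rational function found for
$q\equiv1\pmod{|W|}$ is a sum of non-negative powers of the variable, which
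gives~(b).
\end{proof}

\section{The multiplicity formula}\label{sec:formula}

\subsection{A mass formula}
Let $H$ be a connected reductive $k$-group with generalised degrees
$(d_i,\eps_i)$. Let $\Omega$ be the quotient of its cocharacter lattice by the
coroot lattice, and put $\phi_v=\phi^{\deg v}$. Superscripts denote invariants
and subscripts coinvariants. A non-zero invariant top form $\omega$ on $H$ over
$k$ defines such a form on each inner form of $H$. Put
$$\nu_v:=|k_v|^{\dim H}|H(k_v)|^{-1}|\omega|_v,$$
so that $H(\cO_v)$ has volume one.

Let $H'$ be an inner form of $H$ over $K_v$ with anisotropic centre. Serre's
Euler--Poincar\'e measure \cite{Se71} on $H'(K_v)$ is
$$\mu_v=\Big(\sum_\sigma(-1)^{\dim\sigma}\nu_v(H'(K_v)_\sigma)^{-1}\Big)\nu_v,$$
the sum being over the orbits of cells in the subdivided building. Let
$e(H')=(-1)^{\rk_{K_v}H-\rk_{K_v}H'}$ be the Kottwitz sign. The next lemma is a
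case of Gross's local functional equation \cite[\S5]{Gr97}. We include a proof
valid in any characteristic.

\begin{lem}\label{l:local}
 We have $\mu_v=e(H')\,|\Omega_{\phi_v}|^{-1}
 \prod_i\big(1-(\eps_iq^{d_i-1})^{\deg v}\big)\,\nu_v$.
\end{lem}

\begin{proof}
Replacing $k$ by $k_v$, we may assume $\deg v=1$. We use Bruhat--Tits theory as
in \cite{KP23}. Over the maximal unramified extension $H'$ splits. Its Frobenius
$\tau$ stabilises an apartment and an alcove in it, and has linear part in
$W_H\phi$. The kernel of the Kottwitz homomorphism has index $|\Omega^\phi|$ in
$H'(K_v)$. Its orbits on facets are represented by the sets $F^\tau$, for $F$ a
$\tau$-stable face of the alcove. The stabiliser of $F^\tau$ in this kernel is a
parahoric subgroup $\cP_F$, with reductive quotient $H_F$ say.

The Iwahori group schemes of $H$ and $H'$ become isomorphic over the unramified
extension, compatibly with $\omega$. So the volumes of the Iwahori subgroups are
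proportional to the orders of their reductive quotients. It follows that
$$\nu_v(\cP_F)=|H_F(k)|_{p'}/|H(k)|_{p'}=e(H')D_{H_F}/D_H,$$
and therefore
$$\mu_v=e(H')\,|\Omega^\phi|^{-1}D_H
  \sum_F(-1)^{\dim F^\tau}D_{H_F}^{-1}\ \nu_v.$$

Let $\mathbb T$ be the quotient of the reduced apartment by the coroot lattice.
It is a compact torus tiled by alcoves, on which $W_H$ acts with the closed
alcove as strict fundamental domain. The sum over $F$ is the value at $x=q$ of
the graded alternating trace of $\tau$ on the complex
$(C_*(\mathbb T)\otimes\operatorname{Sym}V)^{W_H}$. Here we use that
$(-1)^{\dim F}\det(\tau|F)=(-1)^{\dim F^\tau}$. The homology of $\mathbb T$ is
the exterior algebra on the span of the coroots. Passing to homology and using
\eqref{e:solomon}, we find that the sum equals
$D_H^{-1}\prod_{d_i>1}(1-\eps_iq^{d_i-1})$. Finally,
$|\Omega_\phi|/|\Omega^\phi|=\det(1-\phi,\Omega\otimes\CC)
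=\prod_{d_i=1}(1-\eps_i)$.
\end{proof}

We need three global results.
\begin{itemize}
\item[(T1)] $H^1(K_v,H)$ is in bijection with the torsion subgroup of
 $\Omega_{\phi_v}$. A family of local classes, almost all trivial, comes from
 $H^1(K,H)$ if and only if its images in $\Omega_\phi$ add up to zero. This is
 Kottwitz's theorem; see \cite{Th11,BK23} for function fields.
\item[(T2)] An inner form $H'$ of $H$ over $K$ has Tamagawa number
 $|\Pic H'|/|\ker^1(K,H')|$ (see \cite{Ro21}, building on the work of Gaitsgory
 and Lurie). Here $|\Pic H'|$ is the order of the torsion subgroup of
 $\Omega_\phi$ \cite{CT08}.
\item[(T3)] For such $H'$ we have $\prod_ve(H'_{K_v})=1$ \cite{Ko83}.
\end{itemize}

\begin{prop}\label{p:mass}
 The numbers $\chi^{(2)}(\Aut E)$ are defined for all $H$-torsors $E$ on $U$,
 and their sum over the isomorphism classes is $(-1)^{a(H)}L_U(H)$.
\end{prop}

\begin{proof}
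Let $a=a(H)$ and $a_v=a(H_{k_v})\ge a$. The group of $A$-points of the connected
centre has rank $\sum_{v\in S}a_v-a$. Suppose this rank is positive. Then each
$\Aut E$ has infinite centre, so the sum vanishes by (E3). Also $L_U(H)=0$,
since the rank is the number of pairs $(i,l)$ with $d_i=1$ and
$\eps_i\alpha_l=1$. So assume that the rank is zero. Then either $a_v=0$ for all
$v\in S$, or $S=\{v\}$ and $a_v=a>0$.

\emph{Case 1: $a_v=0$ for all $v\in S$.} By the theorems of Lang and Hensel, a
class $\xi\in H^1(K,H)$ extends to $U$ if and only if it is trivial at all
$v\notin S$. Let $H_\xi$ be the twisted group and $\bA^S$ the ad\`eles away from
$S$. The extensions of $\xi$ form the double quotient groupoid
$H_\xi(K)\backslash H_\xi(\bA^S)/H(\hA)$. Their automorphism groups are lattices
in $H_\xi(K_S)$ \cite{Ha69}. By \S\ref{s:L2} applied to the building, they
contribute the volume of $H_\xi(K)\backslash H_\xi(\bA)$ for the measure
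$\mu=\prod_{v\in S}\mu_v\prod_{v\notin S}\nu_v$.

The Tamagawa measure is
$$q^{(1-g)\dim H}\prod_iZ_X(\eps_i^{-1}q^{-d_i})^{-1}\prod_v\nu_v
  =\prod_iZ_X(\eps_iq^{d_i-1})^{-1}\prod_v\nu_v.$$
The equality follows from $Z_X(x)=(qx^2)^{g-1}Z_X(1/qx)$, together with
$\sum_i(2d_i-1)=\dim H$ and $\prod_i\eps_i=\pm1$. Now
$Z_U(x)=Z_X(x)\prod_{v\in S}(1-x^{\deg v})$. So by Lemma~\ref{l:local} and (T3),
$\mu$ is $L_U(H)\prod_{v\in S}|\Omega_{\phi_v}|^{-1}$ times the Tamagawa
measure.

For $v\in S$ the group $\Omega_{\phi_v}$ is finite and maps onto $\Omega_\phi$.
By (T1), the classes $\xi$ in question have
$|\Omega_\phi|^{-1}\prod_{v\in S}|\Omega_{\phi_v}|$ different families of
localisations. The set of classes with the same localisations as $\xi$ has
$|\ker^1(K,H_\xi)|$ elements. By (T2) their Tamagawa numbers add up to
$|\Omega_\phi|$. The total is therefore $L_U(H)$.

\emph{Case 2: $S=\{v\}$ and $a_v=a>0$.} Let $C\cong\mathbb G_m^a$ be the maximal
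split central torus. Case~1 applies to $\bar H=H/C$. As $|S|=1$, the Brauer
group of $U$ is trivial, so each $\bar H$-torsor $\bar E$ lifts to an $H$-torsor
$E$. The finite group $\Pic(U)^a$ acts transitively on the classes of lifts.
There is an exact sequence
$$1\to C(k)\to\Aut E\to\Aut\bar E\to\Pic(U)^a,$$
and the image of the last map is the stabiliser of the class of $E$. So the
lifts of $\bar E$ contribute $(|\Pic U|/(q-1))^a\chi^{(2)}(\Aut\bar E)$. Since
$Z_U(1)=-|\Pic U|/(q-1)$ and $L_U(H)=Z_U(1)^aL_U(\bar H)$, the result follows.
\end{proof}

\subsection{The unstable region}\label{s:unstable}
Let $M=M_I$. We have $H^1(K,M)=1$ by Hilbert's Theorem~90 and \cite{Ha75}, and
there are finitely many $M$-torsors on $U$ by \cite{Ha69}. Fix one, $E$, and
trivialise it over $K$ and over $\hA$. This makes $\Ga:=\Aut E$ an
$S$-arithmetic subgroup of $M(K)$ and embeds it in $M(\hA)$. Let $\Ga'$ be the
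kernel of reduction at one closed point of $U$. It is normal of finite index in
$\Ga$. It embeds in a pro-$p$ group, so its finite subgroups are $p$-groups.

The image of $\Ga$ in $(M/M_\der)(A)$ modulo torsion is isomorphic to some
$\ZZ^b$, which acts on $\RR^b$ with its cubical structure. Let $\cB$ be the
barycentric subdivision of the product of $\RR^b$ with the Bruhat--Tits
buildings of $M_\der$ at the places in $S$. This is a CAT(0) complex on which
$\Ga$ acts with finite stabilisers. Since $\Ga\cap M_\der(K)$ is a lattice in
$M_\der(K_S)$, the sum of $1/|\Ga_\sigma|$ over the orbits of simplices
converges.

Let $\cB_\infty$ be the subcomplex of simplices with $\Ga'_\sigma\ne1$. Outside
it we have $|\Ga_\sigma|\le|\Ga:\Ga'|$. So there are only finitely many
$\Ga$-orbits of simplices outside $\cB_\infty$.

Let $\Delta$ be the Tits building of $M$ over $K$. For $\ga\in\Ga$ let
$\cC(\ga)$ be the augmented chain complex of $\Delta^\ga$, shifted up by one. It
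has a basis indexed by the parabolic $K$-subgroups $P$ containing $\ga$, with
$P=M$ in degree zero.

\begin{lem}\label{l:contractible}
 If a subgroup $D\le M(K)$ has a non-trivial finite normal $p$-subgroup $Q$,
 then $\Delta^D$ is contractible.
\end{lem}

\begin{proof}
The group $Q$ lies in the simply connected group $M_\der$, and $[K:K^p]=p$. So
by Gille's theorem \cite{Gi02}, $Q$ lies in the unipotent radical of a parabolic
$K$-subgroup $P$. By Borel and Tits \cite[\S\S2--3]{BT71}, $P$ can be chosen to
contain $N_{M(K)}(Q)$. Then $P$ is a simplex of $\Delta^D$. No opposite of $P$
contains $Q$. Hence the barycentre of $P$ has no antipode in the convex set
$\Delta^D$, and we can contract $\Delta^D$ to it along geodesics.
\end{proof}

\begin{lem}\label{l:unstable}
 Let $\ga\in\Ga$ have finite order and $Z=C_\Ga(\ga)$. Then
 $C_*(\cB^\ga,\cB_\infty^\ga)$ and $\cC(\ga)$ are quasi-isomorphic complexes of
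 $\CC Z$-modules.
\end{lem}

\begin{proof}
As $\cB^\ga$ is contractible, it suffices to connect $\cB_\infty^\ga$ and
$\Delta^\ga$ by $Z$-maps which are homotopy equivalences. Let $\cP$ be the poset
of non-trivial finite subgroups of $\Ga'$ normalised by $\ga$. For
$Y=\cB_\infty^\ga$ or $Y=\Delta^\ga$, consider the poset of pairs $(Q,\sigma)$,
where $Q\in\cP$ fixes the simplex $\sigma$ of $Y$. By Quillen's fibre lemma
\cite[\S1]{Qu78}, both of its projections are homotopy equivalences provided
that all their fibres are contractible.

The fibre over $Q$ is the fixed point set of the finite group
$Q\langle\ga\rangle$ in $\cB$ or in $\Delta$. It is contractible by the CAT(0)
property or by Lemma~\ref{l:contractible}, respectively. The fibre over a
simplex $\sigma$ of $\cB_\infty^\ga$ has the largest element $\Ga'_\sigma$.

The fibre over a proper parabolic subgroup $P\ni\ga$ consists of the $Q\in\cP$
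contained in $P$. The group $N'=\Ga'\cap R_u(P)(K)$ is infinite, locally finite
and normal in $\Ga\cap P(K)$. So it contains some $Q_0\in\cP$. For $Q$ in the
fibre, $QN'$ is locally finite, so $\langle Q,Q_0\rangle$ is finite and lies in
the fibre. The inclusions $Q\le\langle Q,Q_0\rangle\ge Q_0$ now contract the
fibre.
\end{proof}

\begin{prop}\label{p:brown}
 The hyperhomology $H_*(\Ga,\cC(1)\otimes\rho_I)$ is finite-dimensional. Its
 Euler characteristic is
 $$\sum_{[s]}(-1)^{a(C_M(s))-a(M)}\chi^{(2)}(C_\Ga(s))\,\tr\rho_I(s),$$
 where the sum runs over the classes of elements of $\Ga$ of finite order prime
 to $p$, and $a$ denotes the $K$-rank of the centre.
\end{prop}

\begin{proof}
The complex $C_*(\cB,\cB_\infty)$ is bounded and consists of finitely generated
projective $\CC\Ga$-modules. By Lemma~\ref{l:unstable} with $\ga=1$, the
hyperhomology is thus finite-dimensional. Its Euler characteristic is
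$$\sum_\sigma\frac{(-1)^{\dim\sigma}}{|\Ga_\sigma|}
  \sum_{\ga\in\Ga_\sigma}\tr\rho_I(\ga),$$
with $\sigma$ running over the orbits outside $\cB_\infty$. Group the orbits of
pairs $(\sigma,\ga)$ by the class of $\ga$, and put $Z=C_\Ga(\ga)$. The
coefficient of $\tr\rho_I(\ga)$ is the finite sum of
$(-1)^{\dim\sigma}/|Z_\sigma|$ over the $Z$-orbits of simplices of $\cB^\ga$
outside $\cB_\infty^\ga$. By (E1), (E2) and Lemma~\ref{l:unstable}, it equals
$\chi_Z(\cC(\ga))$. If $p$ divides the order of $\ga$, this is zero by
Lemma~\ref{l:contractible}.

Now let $\ga=s$ have order prime to $p$, and put $H=C_M(s)$. For a parabolic
$K$-subgroup $P\ni s$, the group $P\cap H$ is a parabolic $K$-subgroup of $H$.
If it is proper, the stabiliser of $P$ in $Z$ has the infinite locally finite
normal subgroup $Z\cap R_u(P\cap H)(K)$. By (E2) and (E3), these $P$ contribute
nothing.

The remaining $P$ contain $H$ and are fixed by $Z$. They are the parabolic
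subgroups defined by the cocharacters of the maximal split central torus of $H$.
So they correspond to the faces of the arrangement cut out by the roots of $M$
in a real vector space of dimension $a(H)-a(M)$. The degree of $P$ in $\cC(s)$
is the dimension of its face. The sum of $(-1)^{\dim}$ over all faces is
$(-1)^{a(H)-a(M)}$, whence $\chi_Z(\cC(s))=(-1)^{a(H)-a(M)}\chi^{(2)}(Z)$.
\end{proof}

\subsection{Summing over torsors}

\begin{proof}[Proof of Theorem~\ref{t:formula}]
We sum Proposition~\ref{p:brown} over all $M$-torsors $E$ on $U$, for $M=M_I$.
Let $s\in\Aut E$ have finite order prime to $p$. The induced map from $U$ to the
adjoint quotient of $M$ has finite image. As $U$ is geometrically connected and
reduced, it is given by a $k$-point. This point corresponds to a unique
semisimple class $[t]$ of $M(k)$. Then $s$ is a section of the bundle with fibre
the closed class $M/C_M(t)$, that is, a reduction of $E$ to $C_M(t)$. Hence the
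groupoid of pairs $(E,s)$ is the disjoint union, over $[t]$, of the groupoids of
$C_M(t)$-torsors on $U$.

Such torsors are trivial over $\hA$, so $s$ is conjugate to $t$ in $M(\hA)$.
Also $C_M(s)$ is an inner form of $C_M(t)$ over $K$, so
$a(C_M(s))=a(C_M(t))$. Since $a(M)=r-|I|$, Proposition~\ref{p:mass} yields
\begin{equation}\label{e:sum}
 \sum_E\chi\big(H_*(\Aut E,\cC(1)\otimes\rho_I)\big)
  =(-1)^{r-|I|}\Lambda_I(\rho).
\end{equation}

Let $J\subseteq I$ and $P=P_J\cap M$. The parabolic subgroups of type $J$ lie in
degree $|I|-|J|$ of $\cC(1)$. Their orbits under the various groups $\Aut E$
correspond to the classes of $P$-torsors on $U$, and the stabilisers are the
automorphism groups of these torsors. As $U$ is affine, each $P$-torsor is
induced from an $M_J$-torsor $E'$, unique up to isomorphism. Its automorphism
group is the extension of $\Aut E'$ by a locally finite group which is dense in
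$R_u(P)(\hA)$. So its homology with coefficients in $\rho_I$ is
$H_*(\Aut E',\rho_J)$.

By Shapiro's lemma and induction on $I$, all groups $H_*(\Aut E,\rho_I)$ are
finite-dimensional. Let $e_I$ be the sum of their Euler characteristics over
$E$. Then \eqref{e:sum} reads
$\sum_{J\subseteq I}(-1)^{|I|-|J|}e_J=(-1)^{r-|I|}\Lambda_I(\rho)$. By M\"obius
inversion,
$$e_\Pi=\sum_{I\subseteq\Pi}(-1)^{r-|I|}\Lambda_I(\rho).$$

By strong approximation, every $G$-torsor on $U$ is trivial and $G(A)$ is dense
in $G(\hA)$. So $e_\Pi=\chi(H_*(G(A),\rho))$. Let $\mathcal K$ be an open normal
subgroup of $G(\hA)$ acting trivially on $\rho$, and let
$\Ga_1=G(A)\cap\mathcal K$. Harder's theorem \cite{Ha77} states that
$H_j(\Ga_1,\CC)=0$ for $j\ne0,r|S|$, and identifies $H_{r|S|}(\Ga_1,\CC)$ with
$\Hom_{G(K_S)}(\St_S,\mathcal A_0^{\mathcal K})$. This identification regards a
top-dimensional cycle as a compactly supported function on
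$\Ga_1\backslash G(K_S)$, so it is equivariant for
$G(A)/\Ga_1=G(\hA)/\mathcal K$. The homology is defined over $\mathbb Q$, so it
is self-dual as a representation of this finite group. Tensoring with $\rho$ and
taking coinvariants gives $e_\Pi=\dim\rho^{G(\hA)}+(-1)^{r|S|}\cN(\rho)$.
\end{proof}

\section{Deligne's conjectures for $G$}\label{sec:proofs}

\subsection{The Lefschetz property}

\begin{proof}[Proof of Theorem~\ref{t:lefschetz}]
Passing from $X$ to $X_m$ replaces $q$ by $q^m$ and each $\alpha_l$ by
$\alpha_l^m$. By Propositions~\ref{p:families} and~\ref{p:dwork} there are
endomorphisms $\Theta_{I,\bj}$ such that
$\langle\rho_{m,I}R_\bj,\St\rangle_{M_I(k_m)}=\tr\Theta_{I,\bj}^m$ for all $m$.
Theorem~\ref{t:formula} and Lemma~\ref{l:almost} now give
$$\langle\rho_m,1\rangle+(-1)^{r|S_m|}\cN(\rho_m)
  =\sum_{I,\bj}(-1)^{|I|+|\bj|}\tr\big((\alpha^\bj\Theta_{I,\bj})^m\big).$$
The number $\langle\rho_m,1\rangle$ is $1$ if all $\theta_v$ are trivial and $0$
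otherwise. A place of degree $d$ has $\gcd(d,m)$ places above it, and
$(-1)^{\gcd(d,m)}$ is $-1$ for odd $d$ and $(-1)^m$ for even $d$. So
$(-1)^{r|S_m|}=\eps\,{\eps'}^m$ for fixed signs $\eps,\eps'$. This proves~(1),
and (2) follows from Proposition~\ref{p:eigen}(a).
\end{proof}

\subsection{The Euler characteristic}
By Lemma~\ref{l:almost} and Proposition~\ref{p:eigen}(b) there are polynomials
$F_I\in\ZZ[x,y_1,\dots,y_n]$ such that
\begin{equation}\label{e:poly}
 F_I(q,y_1,\dots,y_n)=\sum_{[t]}\prod_i
  \frac{\prod_l(1-y_l\eps_iq^{d_i-1})}{1-\eps_iq^{d_i}}
\end{equation}
for all prime powers $q\equiv1\pmod{|W|}$. Here $[t]$ runs over the semisimple
classes of $M_I(\FF_q)$, and the $(d_i,\eps_i)$ belong to $C_{M_I}(t)$.

We compare $F_\Pi$ with a point count for the adjoint group $G^*$. Let $q$ be
any power of a prime not dividing $|W|$. Write $\mathsf P_I$ for the group of
$\FF_q$-points of the standard parabolic subgroup $P_I^*$, and $\mathsf N$ for
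the unipotent radical of $\mathsf P_\emptyset$. Let $u$ be the product of the
simple root elements $u_\alpha(1)$. Its centraliser in $G^*$ is connected
unipotent of dimension $r$, and $P_\emptyset^*$ is the only Borel subgroup
containing it \cite[\S5.1]{Ca85}. Hence the regular unipotent elements of $G^*$
in $\mathsf P_I$ form a single class of $\mathsf P_I$, with centraliser order
$q^r$.

\begin{lem}\label{l:parabolic}
 Let $I\ne\Pi$. There is $\chi_0\in\Irr(\mathsf P_I)$ with
 $|\mathsf P_I|/\chi_0(1)=|\mathsf N|$ and $\chi_0(u)=(-1)^r$. For any other
 $\chi\in\Irr(\mathsf P_I)$, either $\chi(u)=0$ or $q-1$ divides
 $|\mathsf P_I|/\chi(1)$.
\end{lem}

\begin{proof}
The characteristic function of the regular elements of $\mathsf N$ is a linear
combination of linear characters $\eta$ that are trivial on the non-simple root
subgroups. So if $\chi(u)\ne0$, then $\chi$ is a constituent of some
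$\Ind_{\mathsf N}^{\mathsf P_I}\eta$. Let $D\subseteq\Pi$ be the set of roots on
whose root subgroup $\eta$ is non-trivial. For $\alpha\in\Pi\setminus I$, the
unipotent radical $\mathsf N^\alpha$ of $\mathsf P_{\Pi\setminus\{\alpha\}}$ is
normal in $\mathsf P_I$.

Suppose some $\alpha\notin I$ is not in $D$. Then $\chi$ factors through
$\mathsf P_I/\mathsf N^\alpha$. This group has a central subgroup of order
$q-1$, so $q-1$ divides $|\mathsf P_I|/\chi(1)$.

Otherwise, if $I\ne\emptyset$, choose $\alpha\notin I$ adjacent to $I$ in the
connected Dynkin diagram. Let $I'\subsetneq I$ consist of the roots orthogonal
to $\alpha$. The stabiliser of $\eta|_{\mathsf N^\alpha}$ in $\mathsf P_I$
contains $\mathsf N$. By the Bruhat decomposition it is a union of double cosets
whose Weyl group elements fix $\alpha$, so it lies in $\mathsf P_{I'}$. By
Clifford theory, all irreducible constituents of
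$\Ind_{\mathsf N}^{\mathsf P_{I'}}\eta$ induce irreducibly to $\mathsf P_I$.
Induction preserves the ratio of group order to degree, so we may replace $I$ by
$I'$ and repeat.

This process ends either in the previous case, or with $I=\emptyset$ and
$D=\Pi$. The maximal torus acts simply transitively on the characters $\eta$
with $D=\Pi$. So they all induce to the same irreducible character of
$\mathsf P_\emptyset$. By the steps above, this induces to an irreducible
character $\chi_0$ of $\mathsf P_I$. As $u$ lies in only one Borel subgroup,
$\chi_0(u)$ is the sum of $\eta(u)$ over these $\eta$, which is $(-1)^r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:euler}]
Note that $n-1=2g-2+\kappa\ge1$. As $p\nmid|W|$, for all sufficiently divisible
$m$ we have $|S_m|=\kappa$ and $q^m\equiv1\pmod{|W|}$. For these $m$,
Theorem~\ref{t:formula} reads
$$1+(-1)^{r\kappa}\cN_m
  =\sum_I(-1)^{r-|I|}F_I(q^m,\alpha_1^m,\dots,\alpha_n^m).$$
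For $I\ne\Pi$, every centraliser in $M_I$ has the generalised degree $(1,1)$, so
$F_I(x,1,\dots,1)=0$. By linear independence of the functions
$m\mapsto\beta^m$, the sums of the coefficients on both sides agree. Thus
$$\sum_in_i=\nu:=(-1)^{r\kappa}\big(F_\Pi(1,\dots,1)-1\big).$$

Let $Y_I$ be the variety of tuples $(a_1,b_1,\dots,a_g,b_g,c_2,\dots,c_\kappa)$
in $P_I^*$, with all $c_i$ regular unipotent in $G^*$, such that
$\prod_j[a_j,b_j]\,u\,c_2\cdots c_\kappa=1$. Every parabolic subgroup containing
$u$ is standard. So the irreducible tuples form
$Y:=Y_\Pi\setminus\bigcup_{I\ne\Pi}Y_I$. Over $\CC$, the fibres of the
surjection $Y\to\cM$ are orbits of the unipotent group $C_{G^*}(u)$, hence
affine spaces. So $\chi(\cM)=\chi(Y(\CC))$.

Now let $q\equiv1\pmod{|W|}$ be an arbitrary prime power, unrelated to $X$.
Frobenius' formula gives
$$|Y_I(\FF_q)|=q^{-r(\kappa-1)}\sum_{\chi\in\Irr(\mathsf P_I)}
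  \Big(\frac{|\mathsf P_I|}{\chi(1)}\Big)^{n-1}\chi(u)^\kappa.$$
For $I\ne\Pi$ this is congruent to $(-1)^{r\kappa}$ modulo $q-1$, by
Lemma~\ref{l:parabolic}.

For $I=\Pi$ only the semisimple characters contribute. As $G^*$ has connected
centre, these correspond bijectively to the semisimple classes $[t]$ of
$G(\FF_q)$. The character belonging to $t$ has degree $|D_G/D_{C(t)}|$, and its
value at $u$ is the sign of $(-1)^rD_{C(t)}$ \cite[\S\S8.3--8.4]{Ca85}. Since
$n-1\equiv\kappa\pmod2$, the number $|Y_\Pi(\FF_q)|$ is a power of $q$ times
$$(-1)^{r\kappa}\sum_{[t]}D_{C(t)}^{\,n-1}=(-1)^{r\kappa}F_\Pi(q,q,\dots,q),$$
by \eqref{e:poly}. As $Y_I\cap Y_J=Y_{I\cap J}$, inclusion and exclusion give
$|Y(\FF_q)|\equiv\nu\pmod{q-1}$.

Choose a prime $p_0\nmid|W|$ so large that $Y$ has the same compactly supported
Euler characteristic over $\overline\FF_{p_0}$ as over $\CC$. Let $\ell\ne p_0$
be any prime. The eigenvalues of Frobenius on $\ell$-adic cohomology are
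$\ell$-adic units. So if $q$ is a sufficiently divisible power of $p_0$, then
$q\equiv1\pmod{\ell|W|}$, and the Grothendieck--Lefschetz formula gives
$|Y(\FF_q)|\equiv\chi(Y(\CC))\pmod\ell$. Hence $\chi(\cM)\equiv\nu$ modulo all
primes but one, and $\chi(\cM)=\nu$.
\end{proof}

\subsection{Explicit results for $\mathrm{SL}_2$ and $G_2$}

\begin{exmp}
 Let $G=\mathrm{SL}_2$ and $z=\gcd(2,q-1)$. Theorem~\ref{t:formula} gives
 $$1+(-1)^{|S|}\cN(1)
   =z\,Z_U(q)-\frac{q-1+z}2\,Z_U(1)+\frac{q+1-z}2\,Z_U(-1).$$
 For the projective line with three or four rational points removed, we find
 $\cN(1)=z-1$ and $\cN(1)=z(q-3)+3$, respectively. For an elliptic curve with
 its origin removed, $\cN(1)=(z-1)q$. In each case $\sum_in_i$ is different for
 $p=2$ and for odd $p$. So some hypothesis on $p$ is needed in
 Theorem~\ref{t:euler}.
\end{exmp}

\begin{exmp}
 Let $G$ be of type $G_2$, $U=\mathbb P^1\setminus\{0,1,\infty\}$ and
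 $q\equiv1\pmod6$. Then $Z_U(x)=(1-x)^2/(1-qx)$, so only the classes with
 $a(C(t))=0$ contribute. They are as follows \cite{CR74}, where $\zeta$ is a
 primitive cube root of unity.
 $$\begin{array}{c|c|c}
  C(t)&(d_i,\eps_i)&\text{number of classes}\\ \hline
  G_2&(2,1),(6,1)&1\\
  A_2&(2,1),(3,1)&1\\
  A_1^2&(2,1),(2,1)&1\\
  A_1\Phi_2&(2,1),(1,-1)&q-1\\
  \Phi_2^2&(1,-1),(1,-1)&(q-1)(q-3)/12\\
  \Phi_3&(1,\zeta),(1,\zeta^2)&(q-1)(q+2)/6\\
  \Phi_6&(1,-\zeta),(1,-\zeta^2)&q(q-1)/6
 \end{array}$$
 No individual $L$-value is a polynomial in $q$, but adding them up gives
 $$\cN(1)=q^4-2q^3+2q^2-q-1.$$
 By Theorem~\ref{t:euler}, the eight-dimensional variety $\cM$ has Euler
 characteristic $-1$.
\end{exmp}

\end{document}
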